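\documentclass{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\mtb}{\overline{tb}}
\newcommand{\wt}{\widetilde}

\title[Thurston--Bennequin numbers and Anosov flows]{A Jones--Kawamuro type theorem and the finiteness of Anosov flows on hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An Anosov flow with orientable foliations is tangent to a positive and a negative contact structure. On a hyperbolic 3-manifold, we show that the free homotopy classes of closed orbits are detected by the sum of the maximal Thurston--Bennequin numbers in these two structures. We deduce that a closed orientable hyperbolic 3-manifold carries only finitely many Anosov flows up to orbit equivalence.
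\end{abstract}

\maketitle

\section{Introduction}

Jones \cite{j} suggested that all braids of minimal index with a given closure have the same exponent sum, and Kawamuro \cite{k} extended this to an inequality for braids of any index. The Jones--Kawamuro conjecture was proved by Dynnikov--Prasolov \cite{dp} and LaFountain--Menasco \cite{lm}.

The result concerns two contact structures at once, the standard structure $\xi_+$ on $S^3$ and its mirror image $\xi_-$. A closed braid is transverse to both, and a rectangular diagram defines a link which is Legendrian for both. For a knot type $\mathcal K$ with braid index $b(\mathcal K)$ and arc index $a(\mathcal K)$, the maximal self-linking and Thurston--Bennequin numbers satisfy
\begin{equation}\label{eqn:S3}
\overline{sl}_+(\mathcal K)+\overline{sl}_-(\mathcal K)=-2b(\mathcal K),\qquad
\mtb_+(\mathcal K)+\mtb_-(\mathcal K)=-a(\mathcal K);
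\end{equation}
see \cite{dp}, and \cite{dp2} for a stronger form. Each term on the left involves just one contact structure. Nevertheless, the sums measure the simplest curves adapted to both structures.

Ito \cite{i} asked what survives in other 3-manifolds. He proved a version of the conjecture for planar open books, under restrictions on the monodromy and on the isotopies, and showed that it fails for general open books. For \eqref{eqn:S3} there is a basic obstacle. Unless the monodromy is trivial, one of the two contact structures of an open book is overtwisted \cite{hkm}, and then the left-hand sides are infinite.

Anosov flows supply pairs $\xi_\pm$ in which both structures are tight. In this paper we prove a counterpart of \eqref{eqn:S3} for these pairs, and use it to settle the finiteness conjecture for Anosov flows on orientable hyperbolic 3-manifolds.

We need some notation. Let $M$ be a closed oriented hyperbolic 3-manifold, and let $\phi$ be a smooth Anosov flow on $M$, with generator $X$ and splitting $TM=\R X\oplus E^s\oplus E^u$. Let $\Per(\phi)$ be the set of non-trivial $g\in\pi_1(M)$ such that $g$ or $g^{-1}$ is freely homotopic to a closed orbit, possibly traversed several times. Two flows are \emph{isotopically equivalent} if a homeomorphism isotopic to the identity sends the orbits of one to the orbits of the other. We allow it to reverse their direction.

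We call $\phi$ \emph{orientable} if $E^s$ and $E^u$ are orientable. A \emph{bi-contact pair} for such a flow consists of a positive contact structure $\xi_+$ and a negative contact structure $\xi_-$, both tangent to $X$, such that $E^s,\xi_+,E^u,\xi_-$ define four distinct lines in $TM/\R X$, with $\xi_+,\xi_-$ separating $E^s$ from $E^u$. Every orientable Anosov flow has a bi-contact pair, by Mitsumatsu \cite{mi} and Eliashberg--Thurston \cite{et}. The knots which are Legendrian for both structures are exactly the closed orbits.

For $1\ne g\in\pi_1(M)$, the cover $M_g=\wt M/\langle g\rangle$ is an open solid torus. A knot in a solid torus is a \emph{core} if it is isotopic to the central circle. Fix a framing $f$ of the central circle of $M_g$. If a core $L$ is Legendrian for the lift of $\xi_\pm$, let $tb_\pm(L)$ be its contact framing minus $f$, computed in the orientation for which $\xi_\pm$ is positive. Let $\mtb_\pm(g)$ be the supremum over all such $L$. The sum $\mtb_+(g)+\mtb_-(g)$ does not depend on $f$.

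\begin{theorem}[Jones--Kawamuro type theorem]\label{theorem:main}
Let $\phi$ be an orientable Anosov flow on a closed oriented hyperbolic 3-manifold $M$, with a bi-contact pair $(\xi_+,\xi_-)$. For every non-trivial $g\in\pi_1(M)$,
\[
g\in\Per(\phi)\quad\Longleftrightarrow\quad \mtb_+(g)+\mtb_-(g)\ge0 .
\]
\end{theorem}

As in \eqref{eqn:S3}, the sum does not change when $\xi_+$ and $\xi_-$ are moved by two unrelated isotopies. Since $\Per(\phi)$ determines the flow \cite{bfm}, we obtain a rigidity statement.

\begin{theorem}\label{theorem:rigid}
Let $\phi$ and $\phi'$ be orientable Anosov flows on a closed oriented hyperbolic 3-manifold, with bi-contact pairs $(\xi_+,\xi_-)$ and $(\xi'_+,\xi'_-)$. If $\xi_+$ is isotopic to $\xi'_+$ and $\xi_-$ is isotopic to $\xi'_-$, then $\phi$ and $\phi'$ are isotopically equivalent.
\end{theorem}

Our main application needs no orientability assumption on the flows.

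\begin{theorem}[Finiteness of Anosov flows]\label{theorem:finite}
A closed orientable hyperbolic 3-manifold carries only finitely many Anosov flows up to isotopic equivalence, and in particular up to orbit equivalence.
\end{theorem}

\begin{remark}
Requiring equivalences to preserve the direction of the flow at most doubles the number of classes. By structural stability, Theorem \ref{theorem:finite} also covers Anosov flows generated by $C^1$ vector fields.
\end{remark}

The finiteness conjecture predicts that every closed 3-manifold has finitely many Anosov flows up to orbit equivalence. The classical cases are manifolds with solvable fundamental group \cite{pl} and circle bundles \cite{gh}. For hyperbolic manifolds there is no uniform bound on the number of flows \cite{bom}. Barthelm\'e and Mann, with Bowden, proved finiteness for contact Anosov flows \cite{bm}, and by Marty \cite{ma} this covers all skew $\R$-covered flows. Zung \cite{z} proved finiteness for pseudo-Anosov flows with a positive Birkhoff section on a rational homology sphere. To our knowledge, the case of arbitrary Anosov flows on a hyperbolic manifold was open.

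We take from \cite{bm} the strategy of recovering $\Per(\phi)$ from contact data and then applying the finiteness theorem of Colin--Giroux--Honda \cite{cgh}. The works just cited compare the flow with a Reeb flow and use contact homology, which restricts the flows they can treat. We regard closed orbits as Legendrian knots instead. The use of maximal twisting as an invariant of a contact structure goes back to Kanda \cite{ka} and Giroux \cite{gi}, and the projectivized tangent bundle of the orbit space appears in work of Barbot \cite{ba2}.

Section \ref{sec:review} collects background and explains how Legendrian curves become fronts in the orbit space. Section \ref{sec:ineq} proves a Bennequin type inequality for fronts in an annulus, which involves no dynamics. The three theorems are proved in Section \ref{sec:proof}, using two lemmas whose proofs occupy Section \ref{sec:free}. Section \ref{sec:examples} discusses the hypotheses.

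\section{Anosov flows and fronts}\label{sec:review}

\subsection{The orbit space}
Let $\OO$ be the space of orbits of the lifted flow on $\wt M$, and let $\pi:\wt M\to\OO$ be the projection. We use the following facts.

\begin{description}
\item[(O1)] $\OO$ is a plane and $\pi$ is a smooth principal $\R$-bundle \cite{ba,f1}. The group $\pi_1(M)$ acts on $\OO$ by diffeomorphisms, which preserve orientation because $M$ is oriented. A non-trivial element lies in $\Per(\phi)$ if and only if it has a fixed point in $\OO$.
\item[(O2)] The weak stable and unstable foliations are of class $C^1$ \cite{hps}. They project to transverse invariant foliations $\F^s,\F^u$ of $\OO$ by properly embedded lines. A non-trivial element which preserves a leaf fixes a point of it \cite{ba,f1}.
\item[(O3)] If infinitely many leaves of $\F^s$, or of $\F^u$, are pairwise non-separated in the leaf space, then the manifold contains an incompressible torus \cite{f2}. So this does not happen in $M$.
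\end{description}

By Brouwer's theorem \cite{br}, an orientation-preserving homeomorphism of the plane with a periodic point has a fixed point. Hence
\begin{equation}\label{eqn:power}
g\in\Per(\phi)\iff g^n\in\Per(\phi)\qquad(n\ne0).
\end{equation}

We also need two global results.

\begin{theorem}[Barthelm\'e--Frankel--Mann \cite{bfm}]\label{theorem:bfm}
Two Anosov flows $\phi,\phi'$ on a closed hyperbolic 3-manifold with $\Per(\phi)=\Per(\phi')$ are isotopically equivalent.
\end{theorem}

The theorem in \cite{bfm} applies to transitive flows without trees of scalloped regions. Both conditions hold here: a non-transitive flow has an incompressible transverse torus \cite{bru}, and a scalloped region gives a $\Z^2$ subgroup of $\pi_1(M)$.

\begin{theorem}[Colin--Giroux--Honda \cite{cgh}]\label{theorem:cgh}
A closed oriented atoroidal 3-manifold carries only finitely many tight contact structures up to isotopy.
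\end{theorem}

\subsection{Contact elements}
For a surface $S$, let $\PP S$ be the bundle of tangent lines of $S$. Its canonical contact structure assigns to $(x,\ell)$ the plane of vectors which project into $\ell$. The projection to $S$ of a Legendrian curve is its \emph{front}. In coordinates $(\tau,z)$ on $S$, a line on which $d\tau\ne0$ has the form $\{dz=p\,d\tau\}$, and the contact structure is
\begin{equation}\label{eqn:jet}
\ker(dz-p\,d\tau).
\end{equation}

\begin{lemma}\label{lemma:embed}
For a bi-contact pair $(\xi_+,\xi_-)$, the maps
\[
\iota_\pm:(\wt M,\xi_\pm)\to\PP\OO,\qquad \iota_\pm(q)=\bigl(\pi(q),\,d\pi(\xi_\pm(q))\bigr),
\]
are $\pi_1(M)$-equivariant contact embeddings. In particular, $\xi_+$ and $\xi_-$ are tight.
\end{lemma}

\begin{proof}
Take local coordinates $(x,y,t)$ with $X=\partial_t$. Then $\xi_\pm=\ker(\sin\theta\,dx-\cos\theta\,dy)$ for a function $\theta$, and $\iota_\pm=(x,y,\theta)$. The contact condition says $\partial_t\theta\ne0$, so $\iota_\pm$ is a local contactomorphism. Along an orbit, the line $d\pi(\xi_\pm)$ turns monotonically and is never tangent to $\F^s$. Thus $\iota_\pm$ is injective. Equivariance is clear.

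The universal cover of $\PP\OO$ is the standard contact $\R^3$. An overtwisted disc in $M$ would give one there, contrary to Bennequin's theorem \cite{be}.
\end{proof}

\subsection{Framings of cores}
An isotopy between two cores of a solid torus identifies their framings. The identification does not depend on the isotopy, because after embedding the solid torus in $\R^3$ framings are measured by linking numbers. So the difference between framings of two cores is a well-defined integer. It changes sign with the orientation of the solid torus.

An isotopy of $M$ starting at the identity lifts to $M_g$. Therefore, for a fixed $f$,
\begin{equation}\label{eqn:invariance}
\text{$\mtb_\pm(g)$ depends only on $g$ and the isotopy class of $\xi_\pm$.}
\end{equation}

\section{A Bennequin type inequality for fronts in an annulus}\label{sec:ineq}

Let $K$ be a compact annulus. A \emph{band} over $K$ is a subbundle $Q\subset\PP K$ whose fibers are closed intervals. It is a solid torus, which we orient by the contact structure. Any lift to $Q$ of an essential simple closed curve of $K$ is a core. The tangent direction of the fibers gives it a framing, the \emph{vertical framing}. For a Legendrian core $L\subset\operatorname{Int}Q$, let $tw(L)$ be its contact framing minus the vertical framing.

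We say that a 1-form on $K$ is \emph{transverse} to $Q$ if it vanishes on none of the lines belonging to $Q$. Such a form has no zeros, and the condition is open in the $C^0$ topology.

\begin{proposition}\label{prop:twist}
Let $\beta$ be a smooth closed 1-form transverse to a band $Q$, and let $L\subset\operatorname{Int}Q$ be a Legendrian core. Then $tw(L)\le0$. If $\beta$ is exact, then $tw(L)\le-1$.
\end{proposition}

If $\beta=d\tau$ is exact, the front of $L$ has cusps where $\tau$ is largest and smallest. The content of the proposition is that crossings of the front cannot make up for these cusps. We prove it by re-embedding $Q$ in the standard 3-sphere.

\begin{proof}
Write $\beta=d\tau$, where $\tau$ is real-valued if $\beta$ is exact and circle-valued otherwise. We call the components of the level sets of $\tau$ \emph{leaves}.

\medskip
\noindent{\bf (i): Removing closed leaves.}
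A closed leaf is essential in $K$, since $\tau$ has no critical points. So there is none unless $\beta$ is exact.

Suppose that $\beta$ is exact. Take a smooth homotopy equivalence $K\to\R/\Z$ and lift it to a map $\vartheta:K_n\to\R/n\Z$ on the $n$-fold cover. Fix $B>\max|\tau|$ and put
\[
\tau_n=\tau+B\sin(2\pi\vartheta/n).
\]
Since $d\tau_n-d\tau=O(1/n)$, the form $d\tau_n$ is transverse to the lifted band for large $n$. Every essential closed curve in $K_n$ meets $\{\vartheta=n/4\}$, where $\tau_n>0$, and $\{\vartheta=-n/4\}$, where $\tau_n<0$. Thus $\tau_n$ has no closed leaves. The preimage of $L$ is a core with twisting number $n\cdot tw(L)$, so it suffices to treat this cover.

We may therefore assume in both cases that there are no closed leaves.

\medskip
\noindent{\bf (ii): Cutting $K$ into charts.}
Shrink $K$ slightly so that $\tau|_{\partial K}$ is a Morse function with at least one critical point and with distinct critical values. For a critical point $v$ and a small $\varepsilon>0$, let $K_v$ be the component of $\{|\tau-\tau(v)|\le\varepsilon\}$ containing $v$. Its \emph{ends} are its leaves at the levels $\tau(v)\pm\varepsilon$. There are two possibilities.
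\begin{itemize}
\item A leaf is born or dies at $v$. Then $K_v$ is a half-disc with one end.
\item A leaf splits into two, or two leaves merge, at $v$. Then $K_v$ is Y-shaped. It has one end at one level and two ends, its \emph{legs}, at the other.
\end{itemize}
The rest of $K$ consists of rectangles $K_e$ foliated by arcs. The pieces $K_v$ and $K_e$ are the vertices and edges of a graph $\Gamma$ homotopy equivalent to $K$. On each piece we regard $\tau$ as real-valued.

Orient $K$. Choose positive coordinates $(\tau,z_e):K_e\to I_e\times[0,1]$, where $I_e$ is an interval, and extend them slightly into the adjacent pieces. Choose $R$ so that the slope $p$ of \eqref{eqn:jet} satisfies $|p|<R$ on $Q$ in all these charts. Put $C=R+1$.

Each $K_v$ lies in a foliation box of the original annulus. This gives a positive embedding $(\tau,z_v):K_v\to\R^2$. We adjust $z_v$ so that, near an end adjoining $K_e$,
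\begin{equation}\label{eqn:shear}
z_v=\begin{cases}
z_e+\mathrm{const}+C|\tau-\tau(v)|&\text{at the leg with larger $z_v$},\\
z_e+\mathrm{const}-C|\tau-\tau(v)|&\text{at the leg with smaller $z_v$},\\
z_e+\mathrm{const}&\text{at an end which is not a leg}.
\end{cases}
\end{equation}
To do this, choose the constants so that the legs stay in the same order, and interpolate with the old coordinate using a cut-off function of $\tau$. The new $z_v$ is still strictly increasing along each level of $K_v$, so the chart is still an embedding.

\medskip
\noindent{\bf (iii): Re-embedding $Q$.}
Consider the following rectangles in the $(\tau,p)$-plane, where $R'$ is large:
\[
\Sigma_e=I_e\times[-R,R],\qquad
\Sigma_v=[\tau(v)-\varepsilon,\tau(v)+\varepsilon]\times[-R',R'].
\]
The coordinates $(\tau,p,z)$ embed the parts of $Q$ over $K_e$ and $K_v$ in $\Sigma_e\times\R$ and $\Sigma_v\times\R$. By \eqref{eqn:shear}, the transition maps have the form
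\[
(\tau,p,z)\mapsto(\tau+c_0,\ p+c_1,\ z+c_1\tau+c_2).
\]
They preserve $\alpha=dz-p\,d\tau$ and the vector fields $\partial_p,\partial_z$. Use them to glue the ends of each $\Sigma_e\times\R$ to the sides of the adjacent $\Sigma_v\times\R$. The two legs of a Y-shaped piece are attached along the intervals $[C-R,C+R]$ and $[-C-R,-C+R]$, which are disjoint.

The rectangles therefore form an oriented surface $\Sigma$ homotopy equivalent to $\Gamma$, that is, an annulus. We obtain a principal $\R$-bundle $W\to\Sigma$ with an invariant contact form $\alpha$, and a contact embedding $Q\subset W$.

\medskip
\noindent{\bf (iv): Comparing framings.}
The graph $\Gamma$ has a unique cycle. Call a vertex of the cycle \emph{turning} if the cycle passes through both of its legs. The turning vertices are the local extrema of $\tau$ along the cycle. Their number is even, say $2k$, and
\begin{equation}\label{eqn:k}
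k\ge1\quad\text{if $\beta$ is exact.}
\end{equation}

Choose a simple closed curve $c\subset K$ which follows the cycle. We take it to be $\{z_e=\frac12\}$ in and near each $K_e$ that it visits, a graph over $\tau$ in each non-turning $K_v$, and a U-shaped arc in each turning $K_v$.

We define a Legendrian knot $\Lambda\subset W$. Outside the turning pieces it is the lift of $c$ given by $p=dz/d\tau$. Consider a turning piece whose legs are at the level $\tau(v)+\varepsilon$; the other case is symmetric. The two ends of $c$ have heights $z^+>z^-$ and slopes $C$ and $-C$, respectively. Choose functions $p^+>p^-$ on $(\tau(v),\tau(v)+\varepsilon]$ which equal $\pm C$ near the right endpoint, whose graphs join like a parabola at the left endpoint, and which satisfy
\[
\int(p^+-p^-)\,d\tau=z^+-z^-.
\]
The Legendrian lift of this arc connects the two given ends. Its front in the $(\tau,z)$-plane is an embedded arc with one cusp. This defines $\Lambda$, after increasing $R'$ if necessary. The projection of $\Lambda$ to $\Sigma$ is an embedded essential curve, so $\Lambda$ is a core of $W$.

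In a turning piece, the U-shaped arc is isotopic relative to its ends, inside the strip $|\tau-\tau(v)|\le\varepsilon$, to the front of $\Lambda$ with its cusp rounded off. These isotopies lift to $W$, because $p$ ranges over an interval in each piece. Hence a lift of $c$ to $Q$ is isotopic in $W$ to $\Lambda$. In particular, $L$ is a core of $W$.

The isotopy takes the vertical framing $\partial_p$ to the blackboard framing of the front of $\Lambda$. As usual, each cusp contributes $-\frac12$ to the contact framing relative to the blackboard framing. If $d$ denotes the contact framing of $L$ minus that of $\Lambda$, we get
\begin{equation}\label{eqn:d}
tw(L)=d-k.
\end{equation}

\medskip
\noindent{\bf (v): Applying Bennequin's inequality.}
Round the corners of $\Sigma$ and trivialize $W=\Sigma\times\R$. Then $\alpha=dz+\lambda$, where $d\lambda$ is an area form on $\Sigma$. By Moser's theorem we can identify $\Sigma$ with $S^1\times[a,b]$, with coordinates $(x,y)$, so that $d\lambda=d(-y\,dx)$. After translating the interval $[a,b]$ we have $\lambda=-y\,dx+dh$ for a function $h$. Replacing $z$ by $z+h$ embeds $W$ in the jet space $(J^1S^1,\ dz-y\,dx)$.

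The contact framing of $\Lambda$ is given by $\partial_z$, and its projection to the $(x,y)$-annulus is embedded. Thus $\Lambda$ is isotopic to the zero section as a framed knot.

The contactomorphisms $(x,y,z)\mapsto(x,\delta y,\delta z)$ shrink any compact set into a small neighborhood of the zero section. Identify such a neighborhood with a neighborhood of the Legendrian unknot with $tb=-1$ in the standard $S^3$. Then $L$ becomes a Legendrian unknot with $tb=-1+d$. Bennequin's inequality \cite{be} gives $d\le0$. The proposition follows from \eqref{eqn:k} and \eqref{eqn:d}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

To apply Proposition \ref{prop:twist} we need an annulus and closed 1-forms on it. They come from the next two lemmas, which are proved in Section \ref{sec:free}.

\begin{lemma}\label{lemma:proper}
Let $\phi$ be an orientable Anosov flow on $M$, and let $g\notin\Per(\phi)$ be non-trivial. Then $\langle g\rangle$ acts freely and properly discontinuously on $\OO$. The quotient $A=\OO/\langle g\rangle$ is an open annulus, on which $\F^s$ and $\F^u$ induce co-orientable foliations without closed leaves.
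\end{lemma}

We call a continuous 1-form closed if it is locally the differential of a $C^1$ function.

\begin{lemma}\label{lemma:form}
Let $\F$ be a co-orientable $C^1$ foliation without closed leaves on an open annulus $A$, and let $K\subset A$ be a compact annulus. Then there is a continuous closed 1-form on $K$ whose kernel at every point is the tangent line of $\F$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
\mbox{}

\medskip
\noindent{\bf Case (i): $g\in\Per(\phi)$.}
Let $x\in\OO$ be a fixed point of $g$. The orbit $\pi^{-1}(x)$ projects to a closed orbit $\gamma\subset M_g$. By (O1), the fundamental group of $\wt M-\pi^{-1}(x)$ is that of $\OO-\{x\}$, namely $\Z$. The element $g$ acts trivially on it, since $g$ preserves the orientation of $\OO$. Hence $\pi_1(M_g-\gamma)\cong\Z^2$.

View $M_g$ as the complement of an unknot in $S^3$. This unknot and $\gamma$ form a link with group $\Z^2$, which must be the Hopf link. So $\gamma$ is a core of $M_g$.

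The knot $\gamma$ is Legendrian for both $\xi_+$ and $\xi_-$. Its two contact framings agree, because the two planes are distinct at every point of $\gamma$. The numbers $tb_\pm(\gamma)$ are computed in opposite orientations, so their sum is zero. Therefore $\mtb_+(g)+\mtb_-(g)\ge0$.

\medskip
\noindent{\bf Case (ii): $g\notin\Per(\phi)$.}
Let $L_\pm\subset M_g$ be any $\xi_\pm$-Legendrian cores. We must show that
\begin{equation}\label{eqn:goal}
tb_+(L_+)+tb_-(L_-)\le-1 .
\end{equation}

By Lemma \ref{lemma:proper} and (O1), we can write $M_g=A\times\R$, where $A=S^1\times\R$ and the flow translates the last factor. Choose $T$ so that, with $K=S^1\times[-T,T]$, the solid torus $N=K\times[-T,T]$ contains $L_+\cup L_-$ in its interior. The complement of $N$ is a collar, so $L_\pm$ are cores of $N$.

The maps of Lemma \ref{lemma:embed} descend to contact embeddings $\iota_\pm:(M_g,\xi_\pm)\to\PP A$, and $Q_\pm=\iota_\pm(N)$ are bands over $K$. Take as $f$ the framing which the flow direction gives to the central circle of $A\times\{0\}$. Both maps $\iota_\pm$ send $f$ to the vertical framing. Each of them respects the orientations defined by the contact structures. Hence
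\begin{equation}\label{eqn:tbtw}
tb_\pm(L_\pm)=tw(\iota_\pm(L_\pm)).
\end{equation}

Lemma \ref{lemma:form} gives closed forms $\beta_s,\beta_u$ on $K$ which define $\F^s,\F^u$. Each of them is transverse to both bands. On a line spanned by a vector $w$ and tangent to neither foliation, the product $\beta_s(w)\beta_u(w)$ has a well-defined sign. This sign is constant on each of $Q_+$ and $Q_-$. The two signs are opposite, because $\xi_+,\xi_-$ separate $E^s$ from $E^u$.

Since $H^1(K;\R)$ is one-dimensional, there is a pair $(a,b)\ne(0,0)$ such that
\[
\beta=a\beta_s+b\beta_u
\]
is exact. On one of the two bands we have $ab\,\beta_s(w)\beta_u(w)\ge0$, and $\beta$ is transverse to that band. Thus both bands are transverse to a closed form, and at least one of them is transverse to an exact form.

A continuous closed form on $K$ is the sum of a smooth closed form and the differential of a $C^1$ function. Approximating this function in the $C^1$ norm, we can make our forms smooth without changing their periods or losing transversality. By Proposition \ref{prop:twist}, both numbers in \eqref{eqn:tbtw} are at most $0$, and one of them is at most $-1$. This proves \eqref{eqn:goal}.
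\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:rigid}]
By \eqref{eqn:invariance}, the two pairs give the same value of $\mtb_+(g)+\mtb_-(g)$ for every $g\ne1$. Theorem \ref{theorem:main} shows that $\Per(\phi)=\Per(\phi')$, and Theorem \ref{theorem:bfm} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:finite}]
Let $\widehat M\to M$ be the finite cover corresponding to the kernel of $\pi_1(M)\to H_1(M;\Z/2)$. Every real line bundle on $M$ becomes trivial on $\widehat M$. So every Anosov flow $\phi$ on $M$ lifts to an orientable Anosov flow $\widehat\phi$ on this one closed hyperbolic manifold. Choose a bi-contact pair for each $\widehat\phi$.

Both members of each pair are tight, by Lemma \ref{lemma:embed}. By Theorem \ref{theorem:cgh}, applied to both orientations of $\widehat M$, there are finitely many possibilities for their two isotopy classes. By \eqref{eqn:invariance} and Theorem \ref{theorem:main}, these classes determine $\Per(\widehat\phi)$.

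The flows $\phi$ and $\widehat\phi$ have the same orbit space, and $g^2\in\pi_1(\widehat M)$ for every $g\in\pi_1(M)$. By \eqref{eqn:power},
\[
\Per(\phi)=\{g\in\pi_1(M)\mid g^2\in\Per(\widehat\phi)\}.
\]
Hence only finitely many sets $\Per(\phi)$ occur. Theorem \ref{theorem:bfm} completes the proof.
\end{proof}

\begin{remark}
Let $t_\pm(M)$ be the number of isotopy classes of positive, respectively negative, tight contact structures on $M$. The proofs show that, up to isotopic equivalence, $M$ has at most $t_+(M)\,t_-(M)$ orientable Anosov flows, and at most $t_+(\widehat M)\,t_-(\widehat M)$ Anosov flows in total.
\end{remark}

\section{Elements acting freely on the orbit space}\label{sec:free}

It remains to prove the two lemmas of Section \ref{sec:proof}.

\begin{proof}[Proof of Lemma \ref{lemma:proper}]
By \eqref{eqn:power} and (O2), no non-trivial power of $g$ fixes a point of $\OO$ or preserves a leaf of $\F^s$ or $\F^u$. Also, $g$ preserves the orientation of $\OO$ and the co-orientations of both foliations. All the assertions follow once we know that the action is properly discontinuous.

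Suppose it is not. Then there are points $x_i\to x$ in $\OO$ and distinct integers $n_i$ such that $g^{n_i}x_i$ converges to a point $y$. Choose lifts $\wt x_i\to\wt x$ and $\wt y$ in $\wt M$, and times $t_i$, such that
\[
g^{n_i}\phi_{t_i}(\wt x_i)\to\wt y .
\]
Since $\pi_1(M)$ acts properly discontinuously on $\wt M$, we have $|t_i|\to\infty$. After passing to a subsequence and reversing the flow if necessary, we may assume that $t_i\to+\infty$.

Let $\ell$ and $\ell_\infty$ be the leaves of $\F^u$ through $x$ and $y$. For large $i$, the local strong stable manifold of $\wt x_i$ meets the weak unstable leaf of $\wt x$ at a point $\wt w_i$, and the distance from $\wt w_i$ to $\wt x_i$ tends to zero. The forward flow contracts strong stable manifolds, so $g^{n_i}\phi_{t_i}(\wt w_i)\to\wt y$ as well. Thus the leaves $\ell_i=g^{n_i}\ell$ contain points converging to $y$. These leaves are pairwise distinct. After passing to a subsequence, they cross a transversal $\sigma$ ending at $y$, at points which converge monotonically to $y$.

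Co-orient $\F^u$ so that $\sigma$, directed towards $y$, is positive. Write $m<m'$ if a positive transversal runs from the leaf $m$ to the leaf $m'$. This is a $g$-invariant partial order. The leaves crossed by the interior of such a transversal are exactly those which separate $m$ from $m'$, so they do not depend on the transversal.

Put $h=g^{n_2-n_1}$. Then $\ell_1<\ell_2=h\ell_1$. Since $h$ commutes with $g$, we have $\ell_i<h\ell_i$ for all $i$. Keep $h$ fixed, and pass to a subsequence on which the exponents $n_i$ are congruent modulo the exponent of $h$. Then $\ell_i=h^{j_i}m$ for a single leaf $m$ with $m<hm$. The leaves $\ell_i$ increase, so $j_i$ increases to $+\infty$.

If $j_i<j<j_{i+1}$, then $\ell_i<h^jm<\ell_{i+1}$, and so $h^jm$ crosses $\sigma$ between $\ell_i$ and $\ell_{i+1}$. Consequently the whole sequence $h^jm$ converges to $\ell_\infty$ in the leaf space as $j\to+\infty$. Applying $h^r$, we see that the same sequence converges to $h^r\ell_\infty$ for every $r\in\Z$. The leaves $h^r\ell_\infty$ are thus pairwise non-separated, and they are distinct. This contradicts (O3).
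\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma:form}]
Fix a co-orientation of $\F$. By the Poincar\'e--Bendixson theorem, a half-leaf contained in $K$ would accumulate on a closed leaf. So every $x\in K$ lies on an embedded compact arc of a leaf whose endpoints are outside $K$.

Thicken this arc to a $C^1$ foliation box $[0,1]\times[-1,1]$ whose sides $\{0,1\}\times[-1,1]$ are disjoint from $K$. Let $t$ be the second coordinate, chosen to vanish on the arc and to increase in the direction of the co-orientation. Take a smooth function $\rho\ge0$ supported in $(-1,1)$ with $\rho(0)>0$. The form $\rho(t)\,dt$, extended by zero, is continuous and closed on $K$. It vanishes on $T\F$, is non-negative on positive transversals, and is non-zero near $x$. By compactness, a finite sum of such forms is nowhere zero on $K$.
\end{proof}

\section{Examples and the role of the hypotheses}\label{sec:examples}

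The proof of Theorem \ref{theorem:main} rests on the difference of one between the two bounds in Proposition \ref{prop:twist}. Both bounds are attained.

\begin{example}
Let $K=S^1\times[-1,1]$, with coordinates $(x,y)$. The band $\{|dy|\le|dx|\}$ is transverse to the closed form $dx$, and the circle $y=0$ is the front of a Legendrian core with $tw=0$. The band $\{|dx|\le R|dy|\}$ is transverse to the exact form $dy$. For large $R$ it contains a Legendrian core whose front is embedded and has two cusps, one at the top and one at the bottom. This core has $tw=-1$.
\end{example}

The equivalence in Theorem \ref{theorem:main} does not follow from tightness and transversality of the two contact structures alone.

\begin{example}
On $T^3=(\R/2\pi\Z)^3$, let
\[
\xi_+=\ker(\cos z\,dx-\sin z\,dy+dz),\qquad \xi_-=\ker(\cos z\,dx+\sin z\,dy).
\]
These are tight contact structures of opposite signs. They intersect transversely along the vector field
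\[
X=-\sin z\,\partial_x+\cos z\,\partial_y+\sin2z\,\partial_z .
\]
The closed orbits of $X$ lie in the tori $z\in\frac\pi2\Z$ and are parallel to the $x$-axis or the $y$-axis. So the class $(1,1,0)$ contains no closed orbit. However, a straight curve in this class is $\xi_+$-Legendrian in the torus $z=\pi/4$ and $\xi_-$-Legendrian in the torus $z=-\pi/4$. In both cases the contact framing is the framing given by the torus, so the two Thurston--Bennequin numbers add up to zero.
\end{example}

\begin{remark}
We do not prove the finiteness conjecture for toroidal manifolds. There (O3) and Theorem \ref{theorem:cgh} are not available, and one would have to control Dehn twists along tori which move $\xi_-$ relative to $\xi_+$. We also do not treat pseudo-Anosov flows with singular orbits, along which a bi-contact pair is not defined.
\end{remark}

\end{document}
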